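\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=2em,topsep=3pt,itemsep=3pt,parsep=1pt}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\SPone}{\#\mathrm{P}_1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Adj}{\mathrm{Adj}}
\newcommand{\React}{\mathsf{React}}
\newcommand{\Rotor}{\mathsf{Rotor}}
\newcommand{\Gap}{\mathsf{Gap}}
\newcommand{\Ero}{E^{\mathrm{ro}}}
\newcommand{\Ere}{E^{\mathrm{re}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\eps}{\varepsilon}

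\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Counting Configurations of the Uniform Square-Lattice\\ Ising Model in a Magnetic Field Is \texorpdfstring{$\SPone$}{\#P1}-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hardness proofs for lattice counting problems usually store a computation in an irregular input or in local rules designed for the purpose. The classical models of statistical mechanics offer neither option. This paper proves that the best known of them is nevertheless as hard as its input format permits. Computing the partition function of the Ising model on the $m\times n$ torus, as a polynomial in the Boltzmann weights of one horizontal coupling, one vertical coupling, and one magnetic field, is $\SPone$-complete under polynomial-time Turing reductions. Equivalently, it is $\SPone$-complete to count subsets of the torus by area, horizontal perimeter, and vertical perimeter. Unless $\mathsf{EXP}=\mathsf{NEXP}$, the Onsager--Kaufman solution therefore has no extension to nonzero field that can be evaluated in time polynomial in $m$ and $n$. The proof isolates eigenvalues of the transfer matrix whose eigenvectors carry a program in the distances between their defects.
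\end{abstract}

\section{Introduction}\label{sec:introduction}

Lower bounds in lattice enumeration tend to concern more flexible problems than the ones enumerators try to solve. The classical problems fix a simple local rule and ask for the number of configurations on a regular piece of the lattice. A reduction needs somewhere to put a computation, and it usually finds room by varying the region or by designing the rule. This leaves open whether the classical problems are themselves hard.

The Ising model is the standard example. Onsager \cite{Onsager44} solved it on the square lattice in zero field, with independent horizontal and vertical couplings, and Kaufman \cite{Kaufman49} gave a formula for every finite torus. No such formula is known in a general field. The hardness theorems of Barahona \cite{Barahona82}, Jerrum and Sinclair \cite{JS93}, and Istrail \cite{Istrail00} take a graph or an array of couplings as input, so they do not apply to the uniform model. Luo and Tian \cite{LT26a,LT26b} recently showed that the free energy in a nonzero field satisfies no algebraic differential equation in the coupling. That excludes large classes of closed forms, but it does not exclude an efficient algorithm, which is Wilf's criterion for a formula \cite{Wilf82,Pak18}.

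When only the size varies, the relevant classes are Valiant's $\SPone$ for unary input \cite{Valiant79} and $\#\mathrm{EXP}$ for binary input. Welsh \cite[p.~17]{Welsh93} asked whether one classical lattice problem, counting self-avoiding walks, is $\SPone$-complete. The partial answer in \cite{LOT03} takes a subgraph of the grid as input. Hardness with the size as the only input has been proved for purpose-built rules, including tile sets and Hamiltonians \cite{GI13} and first-order sentences \cite{BVGS15}. The starting point for the present work is the theorem of Chen and Xie \cite{CX26}, who settled a conjecture of Pak \cite{Pak18} by constructing a fixed family of polyominoes whose square tilings are $\#\mathrm{EXP}$-complete to count. Their tiles contain the transition table of a universal machine. The theorem below concerns a rule with two states per site and no designed part.

For $\sigma\in\bits^{\Z_m\times\Z_n}$, consider the $mn$ horizontal pairs $(\sigma_{i,j},\sigma_{i,j+1})$ and the $mn$ vertical pairs $(\sigma_{i,j},\sigma_{i+1,j})$. Let $I(m,n;i_0,i_1,i_2)$ count the arrays with $i_0$ ones, $i_1$ unequal horizontal pairs, and $i_2$ unequal vertical pairs. After an affine change of exponents, these numbers are the coefficients of
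\[
 Z_{m,n}(\alpha,\beta,\eps)=\sum_\sigma
 \alpha^{\#\{\text{horizontal }00\}}\,
 \beta^{\#\{\text{horizontal }11\}}\,
 \eps^{\#\{\text{unequal vertical pairs}\}}.
\]
The Ising partition function with couplings $J_1,J_2$ and field $h$ is
\[
 e^{(J_2-J_1)mn}\,Z_{m,n}\bigl(e^{2J_1-h},e^{2J_1+h},e^{-2J_2}\bigr).
\]

\begin{thm}[Main theorem]\label{thm:main}
With its arguments in unary, the function $I$ is $\SPone$-complete under polynomial-time Turing reductions. With its arguments in binary, it belongs to $\#\mathrm E$, and every function in $\#\mathrm{EXP}$ can be computed in deterministic exponential time from queries to $I$ of polynomial length. In particular, the polynomial $Z_{m,n}$ cannot be computed in time polynomial in $m$ and $n$ unless $\mathsf{EXP}=\mathsf{NEXP}$.
\end{thm}

All three statistics are needed: if any one is ignored, the count takes polynomial time (Proposition~\ref{prop:upper}). Hardness also holds for exact evaluation on any open set of weights, including weak fields at high temperature (Corollary~\ref{cor:open}).

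The difficulty is that three weights leave no room for a program. The proof puts the program in an eigenvector instead. For fixed $n$, the polynomials $Z_{m,n}$ are the power sums of the eigenvalues of the row transfer matrix. Although there are $2^n$ eigenvalues, a chosen cluster can be extracted from polynomially many power sums whenever there are only polynomially many clusters. A bounded number of extractions isolates rows whose defects lie at prescribed distances, in a prescribed order. Interpolation turns these distances into free parameters of a one-dimensional chain. Resonances among those parameters then create the interactions needed to simulate a machine.

Several tools have well-known precedents. Separating contributions by eigenvalue goes back to the interpolation method of Valiant \cite{Valiant79} and Vadhan \cite{Vadhan01}. Creating interactions by perturbation theory is the idea behind the gadgets of Kempe, Kitaev, and Regev \cite{KKR06}. The normal form in Section~\ref{sec:rotor} is a discrete version of semiclassical canonical perturbation theory \cite{GP87}. Simulating a machine by single-letter changes follows Wrochna \cite{Wrochna18}. The main new steps are in Sections~\ref{sec:gap} and~\ref{sec:ising}, which obtain arbitrarily many free parameters from the uniform model.

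\section{Preliminaries}\label{sec:preliminaries}

This section fixes the complexity conventions, records two facts from linear algebra, and defines the intermediate problems.

The class $\SPone$ consists of the $\#\mathrm P$ functions on a one-letter alphabet. A tuple of unary arguments is encoded by a polynomial pairing function. The classes $\#\mathrm E$ and $\#\mathrm{EXP}$ count accepting paths in nondeterministic time $2^{O(\ell)}$ and $2^{\operatorname{poly}(\ell)}$ on inputs of length $\ell$. The symbol $\le_T$ denotes polynomial-time Turing reducibility. All size parameters, exponents, and truncation orders are unary.

Throughout, \emph{bounded} means bounded by a constant that depends only on the function being reduced. Every rational function that an algorithm manipulates has a bounded number of variables. Arithmetic, reduction to lowest terms, series expansion, and interpolation therefore take time polynomial in the degrees and coefficient lengths.

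\begin{prop}[Upper bounds]\label{prop:upper}
The function $I$ lies in $\SPone$ for unary input and in $\#\mathrm E$ for binary input. Its sum over any one of $i_0,i_1,i_2$ is computable in time polynomial in $m$ and $n$.
\end{prop}

\begin{proof}
For membership, guess the array and check the three statistics. Summing over $i_2$ makes the rows independent, and each row is counted by a $2\times2$ transfer matrix. Summing over $i_1$ is symmetric. Summing over $i_0$ gives the zero-field model, whose partition function is a linear combination of four Pfaffians of order $O(mn)$ \cite{MW73}.
\end{proof}

The \emph{moments} of a matrix $A$ are the traces $\tr A^j$.

\begin{lem}[Spectral filter]\label{lem:filter}
Let $A$ be a square matrix over $\K[[s]]$, where $\K$ is a field. Suppose that $A$ is diagonal modulo $s^e$ for some $e\ge1$, and that its diagonal entries modulo $s$ lie among the distinct elements $\mu_1,\ldots,\mu_q\in\K$. The underlying module is a direct sum of invariant summands $V_i$ on which $A\equiv\mu_i\pmod s$. Moreover:
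\begin{enumerate}
\item In a suitable basis, $A|_{V_1}$ is congruent modulo $s^{2e}$ to the principal submatrix of $A$ on the coordinates belonging to $\mu_1$.
\item If $p(z)=\prod_{i\ne1}(z-\mu_i)/(\mu_1-\mu_i)$ and $\pi_r=1-(1-p^r)^r$, then $\pi_r(A)$ is congruent modulo $s^r$ to the projection onto $V_1$. Hence
\[
 \tr\bigl(A|_{V_1}\bigr)^j\equiv\tr\bigl(\pi_r(A)A^j\bigr)\pmod{s^r}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The splitting follows from Hensel's lemma for the characteristic polynomial. Write $A$ in blocks, with the coordinates of $\mu_1$ first. Then $V_1$ is the graph of a matrix $Y\equiv0\pmod s$ satisfying $A_{21}+A_{22}Y=Y(A_{11}+A_{12}Y)$. Since $A_{22}-\mu_1$ is invertible, comparing lowest-order terms gives $Y\equiv0\pmod{s^e}$. The restriction has matrix $A_{11}+A_{12}Y$, which proves (1). For (2), note that $(z-\mu_1)^r$ divides $\pi_r-1$ and that $(z-\mu_i)^r$ divides $\pi_r$ for $i\ne1$.
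\end{proof}

The polynomial $\pi_r$ has degree less than $qr^2$. In every application the $\mu_i$ form an explicit polynomial-size list of rational functions. The moments of $A|_{V_1}$, to any given order, can then be computed in polynomial time from those of $A$. One may subtract $\mu_1$, divide by a power of $s$, and repeat, a bounded number of times. Sometimes $\K$ is a field of Laurent series in a second variable. The coefficients of $\pi_r$ then have poles of polynomial order in that variable, so only a polynomial amount of precision is lost.

\begin{lem}[Perturbation series]\label{lem:series}
Let $H=U+\sum_{r\ge1}t^rV_r$ be a matrix series over a field, indexed by a set with base point $o$. Suppose that $U$ is diagonal and vanishes exactly at $o$, and that each column of each $V_r$ has finite support. There are unique series $E=\sum_{r\ge1}E_rt^r$ and $\psi=e_o+\sum_{r\ge1}\psi_rt^r$, with $\psi_r$ finitely supported and $\psi_r(o)=0$, such that $H\psi=E\psi$.

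If $H=U+tV$ and $V$ is the weighted adjacency matrix of a loopless graph, then
\begin{equation}\label{eq:excursion}
 E=\sum_\omega t^{|\omega|}w(\omega)\prod_{x}\frac1{E-U(x)}.
\end{equation}
Here $\omega$ runs over the walks from $o$ to $o$ that avoid $o$ in between, $w(\omega)$ is the product of the edge weights, and $x$ runs over the intermediate vertices with multiplicity.
\end{lem}

\begin{proof}
At order $t^r$, the equation at $o$ determines $E_r$, and the equation at $x\ne o$ determines $\psi_r(x)$. In the second case, iterate $\psi(x)=t(V\psi)(x)/(E-U(x))$ inside $E=t(V\psi)(o)$.
\end{proof}

Call $E$ the \emph{perturbation series} and $U(x)$ the \emph{energy} of $x$. By uniqueness, conjugating $H$ by a series $1+O(t)$ whose coefficients have finitely supported columns does not change $E$. In the graph case, $E_r$ is homogeneous of degree $r$ in the weights and of degree $r-1$ in the reciprocal energies. Constructing $E$ and $\psi$ modulo $t^{r+1}$ then uses only the vertices within distance $r$ of $o$.

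\subsection{Proof strategy}\label{subsec:strategy}

A \emph{pattern of complexity $c$} is a finite sequence of indeterminates, called \emph{labels}, that uses at most $c$ distinct labels and is a concatenation of at most $c$ segments, each of period at most $c$. Put
\[
 \Delta_N=\Bigl\{\delta\in\Z^{\{0,\ldots,N\}}:\sum_i\delta_i=0\Bigr\},\qquad
 \rho_i=e_{i-1}-e_i,\qquad
 U_a(\delta)=a\cdot\delta+\tfrac12|\delta|^2.
\]
The \emph{roots} $\rho_1,\ldots,\rho_N$ form a basis of $\Delta_N$. The reduction passes through three problems.

\paragraph{Reaction lattices.}
A \emph{reaction system} $\cR$ of span $k\ge2$ and period $P>2k$ is a set of integer vectors indexed by $\Z$, invariant under translation by $P$, with the following properties. The support of each $\nu\in\cR$ has a least element $l$ and greatest element $l+k$, called its \emph{ends}. The nonzero entries of $\nu$ read $1,-2,2,\ldots,-2,2,-1$. The ends lie in the support of no other reaction, and the \emph{idle site} $l+1$ lies in no support at all.

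Given a pattern $\varphi=(\varphi_0,\ldots,\varphi_N)$, take the lattice generated by the reactions supported in $[0,N]$, with energy $U_\varphi$ and base point $0$. Join $\delta$ to $\delta+\nu$ by an edge of weight $w_\nu$, using one indeterminate for each class of reactions modulo $P$. Let $\Ere(\varphi,w;t)$ be the perturbation series. The problem $\React_{\cR,c}$ asks for $\Ere_r$, given $r$ and a pattern of complexity $c$.

\paragraph{Rotor chains.}
Take $\Delta_N$ with energy $U_a$ and base point $0$, and join $\delta$ to $\delta+\rho_i$ by an edge of weight one. Let $\Ero(a;t)$ be the perturbation series. It is even in $t$, because the graph is bipartite. The problem $\Rotor_c$ asks for $\Ero_r$, given $r$ and a pattern $a$ of complexity $c$.

In both problems, a nonzero point within distance $r$ of $0$ has energy
\begin{equation}\label{eq:forms}
 n_0+n_1b_1+\cdots+n_cb_c,\qquad 1\le n_0\le O(r^2),\quad |n_j|\le O(r)\ \ (j\ge1),
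\end{equation}
where the $b_j$ are the labels and the $n_j$ are integers. There are polynomially many such forms. The $r$th power of their product is an explicit denominator, of polynomial size, for the $r$th coefficient. Because $n_0\ge1$, it stays nonzero when labels are identified.

\paragraph{The gap chain.}
Given $G>N\ge1$, index matrices by the compositions $g=(g_0,\ldots,g_N)$ of $G$ into positive parts. Let $\Adj$ be the adjacency matrix of the moves $g\mapsto g\pm\rho_i$. Define diagonal matrices
\[
 \Phi(g)=\sum_{i=0}^N\sum_{\ell=1}^{g_i-1}(g_i-\ell)\,\theta^{2\ell-2},
 \qquad
 B(g)=\sum_{i=1}^N\chi(g_{i-1},g_i).
\]
The function $\chi$ takes values in $\Q(\theta)$ and is specified in \eqref{eq:chi}. It depends only on which of its arguments equal $1$, and it vanishes if neither does. The problem $\Gap$ asks for the $j$th moment of $\Phi+t(\Adj+B)$ as an element of $\Q(\theta)[t]$, given $G,N,j$. Its input contains no pattern.

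\medskip
For every $f\in\SPone$, Sections~\ref{sec:source}--\ref{sec:ising} produce $\cR$, $c$, and $c'$ such that
\begin{equation}\label{eq:chain}
 f\ \le_T\ \React_{\cR,c}\ \le_T\ \Rotor_{c'}\ \le_T\ \Gap\ \le_T\ I.
\end{equation}

\section{Encoding a Counting Computation by Quadratic Constraints}\label{sec:source}

The first step represents a computation tree as a connected component of the zero set of a quadratic polynomial on the Boolean cube. Two Boolean points are adjacent if they differ in one coordinate. Since this adjacency is undirected, the machine must be reversible.

The only external result needed for hardness is the synchronization theorem of Bernstein and Vazirani \cite[Section~4]{BV97}, for a one-bit output. It provides, for each polynomial-time predicate, a deterministic polynomial-time machine with one two-way infinite tape, whose head moves at every step, with the following properties. Every configuration has at most one predecessor. The running time depends only on the input length. The initial state is entered only from the final state. The machine halts on its starting cell, with the answer on a second track of that cell.

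\begin{thm}[Computation tree as a zero set]\label{thm:tree}
Let $f\in\SPone$. There is a finite alphabet $\Sigma$, with a subset of accepting letters, for which the following can be computed from each input in polynomial time: integers $q,d$, a multilinear integer polynomial $\Psi$ of degree two in variables $x_{i,u}$ $(1\le i\le q,\ u\in\Sigma)$, a Boolean zero $x^0$ of $\Psi$, and an affine function $\Theta$. They have these properties.
\begin{enumerate}
\item The coefficient of $x_{i,u}x_{j,v}$ in $\Psi$ is nonnegative, depends only on $u,v,j-i$, and vanishes for $|j-i|\ge2$. The range of $i$ splits into a bounded number of intervals on which $x^0_{i,u}$ and the coefficients of $x_{i,u}$ in $\Psi$ and $\Theta$ do not depend on $i$.
\item The component of $x^0$ among the Boolean zeros of $\Psi$ is a tree. When it is rooted at $x^0$, the variables of accepting letters vanish at all depths less than $d$. The number of vertices of depth $d$ at which such a variable equals $1$ is the value of $f$.
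\item On this tree, $\Theta$ equals $0$ at the root, $2$ at odd depths at least $3$, and $1$ elsewhere.
\end{enumerate}
\end{thm}

\begin{proof}
After padding, the value of $f$ is the number of words in $\bits^\ell$ satisfying a polynomial-time predicate, where $\ell\ge1$ is a strictly increasing polynomial in the input length. The predicate needs no other argument, since $\ell$ determines the input. Take the reversible machine above and delete the instructions leaving its final state.

Add a guessing state and a symbol $?$. The tape initially contains $?^\ell$, and the head starts on the last $?$ in the guessing state. In that state it replaces $?$ by either bit and moves left. On reaching a blank it moves right and enters the old initial state. Every configuration still has at most one predecessor, and the starting configuration has none. Its component in the undirected configuration graph is therefore the computation tree. All branches have one computable length $T$. Keep $T+2$ blank cells on each side of the input, and let $q$ be the resulting number of cells.

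Next, replace each step by changes of one letter at a time. The alphabet $\Sigma$ contains the tape symbols $c$ and head letters $(p,c)$, where $p$ is a state. For each instruction $\iota$ it also contains \emph{senders} $\iota_1,\iota_2$ and \emph{receivers} $(\iota,c)_1,(\iota,c)_2$. Suppose $\iota$ reads $a$ in state $p$, writes $b$, enters $p'$, and moves right. For every tape symbol $c$, it is represented on two neighbouring cells by
\begin{equation}\label{eq:handshake}
 (p,a)\,c\ \to\ \iota_1\,c\ \to\ \iota_1\,(\iota,c)_1\ \to\ \iota_2\,(\iota,c)_1\ \to\
 \iota_2\,(\iota,c)_2\ \to\ b\,(\iota,c)_2\ \to\ b\,(p',c).
\end{equation}
Left moves are mirror images. Call two letters \emph{linked} if an arrow changes one into the other. The \emph{allowed} pairs of consecutive letters are the displayed pairs, two tape symbols, a head letter next to a tape symbol, and a sender or receiver with a tape symbol on the side facing away from its partner cell. A word is \emph{valid} if all its consecutive pairs are allowed and its first and last letters are blank. Two valid words are adjacent if they differ in one position, by linked letters.

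A tape symbol can become a receiver only opposite a sender of the same instruction, and it can become a sender only opposite such a receiver. In a word encoding a configuration, only the head letter can therefore change. It can start an applicable instruction, or it can run \eqref{eq:handshake} backwards towards a predecessor. In each of the five intermediate words, only the two displayed letters can change, and the list of allowed pairs leaves exactly the two displayed neighbours. Hence the component of the starting word is the computation tree with each edge subdivided into six.

Put $n_i=\sum_ux_{i,u}$, and let $\Psi$ be the multilinear form of
\[
 \sum_i(n_i-1)(n_i-2)
 +\sum_i\sum_{\substack{\{u,v\}\text{ not linked}\\u\ne v}}x_{i,u}x_{i,v}
 +\sum_{i<q}\ \sum_{uv\text{ not allowed}}x_{i,u}x_{i+1,v}
 +\sum_{\substack{i\in\{1,q\}\\u\ne\text{blank}}}x_{i,u}.
\]
Every term is nonnegative on Boolean points. At a zero, each cell holds one letter or two linked letters, and every choice of one letter per cell gives a valid word. Two doubly occupied cells would give a $4$-cycle of valid words. Thus the component of the starting word $x^0$ is the previous tree subdivided once more, and each machine step takes twelve edges.

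Call a head letter accepting if it shows the final state and answer $1$. Such a letter first appears at depth $d=12T-1$, once on each accepting branch. Finally, let $x_*$ be the variable of the starting head letter in its starting cell. It equals $1$ exactly at depths $0$ and $1$. The function $\Theta=\sum_i(n_i-1)+1-x_*$ then satisfies (3), and (1) is visible from the formulas.
\end{proof}

\section{Counting Paths with Reaction Lattices}\label{sec:react}

Each Boolean variable is now represented by a reaction, with inner products reproducing the quadratic part of $\Psi$. The zero set of $\Psi$ is selected by the highest-order pole of a perturbation coefficient.

\begin{thm}[Hardness of reaction lattices]\label{thm:react}
For every $f\in\SPone$ there are a reaction system $\cR$ and a constant $c$ such that $f\le_T\React_{\cR,c}$.
\end{thm}

\begin{proof}
Use Theorem~\ref{thm:tree}, and extend the quadratic coefficients of $\Psi$ to all $i\in\Z$ by translation. Divide $\Z$ into identical blocks of a length $L_0\ge5$, with block $1$ starting at site $0$. Each block consists of a header followed by a body.

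The header has three consecutive sites for each letter $u$. The reaction $\nu_{i,u}$ has entry $1$ at the first of these sites in block $i$, and entry $-1$ at the third in block $i+2$. The second site is idle. For each pair of variables in cell $i$, or in cells $i-1$ and $i$, whose product has coefficient $J$ in $\Psi$, the body of block $i$ contains $J$ triples of consecutive sites. On each triple the two corresponding reactions have entries $(-2,0,2)$ and $(0,-2,2)$. All other entries are zero.

This is a reaction system with $k=2L_0+2$ and $P=5L_0$. Distinct reactions have inner product $4J$, and $|\nu|^2\equiv2\pmod4$ for each reaction. For $N+1=(q+2)L_0$, the reactions supported in $[0,N]$ are those with $1\le i\le q$. They are linearly independent because of their ends. Give the lattice they generate the integer coordinates $x$ defined by $\delta=\sum(x_{i,u}-x^0_{i,u})\nu_{i,u}$, and put
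\[
 U^0(x)=4\Psi(x)+\sum_{i,u}\tfrac12|\nu_{i,u}|^2\,x_{i,u}(x_{i,u}-1).
\]
This function vanishes at $x^0$ and has the same quadratic part as $|\delta|^2/2$. Hence there are vectors $\varphi^0,\varphi^1$, supported on the left ends, with $U^0=U_{\varphi^0}$ and $\Theta=\varphi^1\cdot\delta$. By Theorem~\ref{thm:tree}(1), both arise by assigning values to the labels of one pattern of bounded complexity.

A step from a Boolean point to a non-Boolean point reaches a value $U^0\equiv2\pmod4$. The component of $x^0$ in $\{U^0=0\}$ is therefore the tree of Theorem~\ref{thm:tree}.

Query $\Ere_{2d}$ and substitute $\varphi=\varphi^0+\zeta\varphi'$, where $\varphi'$ is the same pattern with new labels. The energies become $U^0+\zeta\,\varphi'\cdot\delta$. For $\delta\ne0$ they remain nonzero, since the substitution is invertible over $\Q(\zeta)$. Multiply by $\zeta^{2d-1}$ and set $\zeta=0$. By homogeneity, this replaces each reciprocal energy by $1/(\varphi'\cdot\delta)$ where $U^0=0$, and by zero elsewhere. The result is the $2d$th perturbation coefficient of the tree with energy $\varphi'\cdot\delta$. It is regular at $\varphi'=\varphi^1$, because $\Theta$ vanishes only at the root. Evaluate it there.

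Finally, give weight $y$ to the reactions of accepting letters and weight $1$ to all others. In \eqref{eq:excursion}, the variable $y$ first occurs at order $t^{2d}$, through the walks that descend directly to an accepting vertex of depth $d$ and return. Each has $2d-1$ intermediate vertices, of which $d-2$ have energy $2$ and the rest have energy $1$. The coefficient of $y^2t^{2d}$ is thus $-2^{2-d}$ times the value of $f$.
\end{proof}

\section{Realizing Reactions in a Rotor Chain}\label{sec:rotor}

A rotor chain has only nearest-neighbour moves. Long reactions emerge when its labels are large and satisfy exactly the linear relations that the reactions impose.

Fix a reaction system. Let $\Omega$ be the generic element of the rational vector space of $P$-periodic sequences orthogonal to every reaction. Its entries are linear forms in a bounded number of indeterminates. Call a finitely supported integer vector $\nu$ \emph{resonant} if $\nu\cdot\Omega=0$, and let $\cL$ be the lattice of resonant vectors in $\Delta_N$. A reaction with left end $l$ can be written as $\nu=\sigma_1+\cdots+\sigma_k$ with $\sigma_j=\pm\rho_{l+j}$. Put
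\begin{equation}\label{eq:amplitude}
 \widehat w_\nu=\prod_{j=1}^{k-1}\frac{-\sigma_j\cdot\sigma_{j+1}}{\bigl((\sigma_1+\cdots+\sigma_j)\cdot\Omega\bigr)^2}.
\end{equation}
Each numerator equals $\pm1$.

\begin{lem}[Short resonances]\label{lem:short}
A nonzero resonant vector supported in $[l,l+k]$ is a multiple of a reaction with ends $l$ and $l+k$. The functions $\widehat w_\nu$, taken once for each class modulo $P$, are well defined and algebraically independent over $\Q$.
\end{lem}

\begin{proof}
Fold vectors modulo $P$ by adding the entries in each residue class. The folding of a resonant vector is a rational combination of folded reactions. If a class occurs in this combination, the vector is nonzero at two sites congruent to the ends of that class. As $P>2k$, these sites must be $l$ and $l+k$. Only one class has those ends, and folding is injective on vectors supported in $[l,l+k]$. This proves the first assertion. In particular, the denominators in \eqref{eq:amplitude} are nonzero.

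For a reaction $\nu$ with left end $l$, put $z_\nu=\sigma_1\cdot\Omega=\Omega_l-\Omega_{l+1}$. The entries of $\Omega$ at idle sites are unconstrained. One may therefore use as coordinates the $z_\nu$ together with coordinates for the non-idle entries.

Consider a proper partial sum $\sigma'_1+\cdots+\sigma'_j$ of a reaction $\nu'$, and let $i$ be the last site of its support. It agrees with $\nu'$ before $i$ and equals $\pm1$ at $i$. If $i$ is not idle, its product with $\Omega$ is nonzero and does not involve $z$. Suppose $i$ is the idle site of a reaction $\nu\ne\nu'$. Subtracting $\pm\rho_i$ leaves a nonzero vector that avoids all idle sites and is too short to be resonant. The product with $\Omega$ is then $\pm z_\nu$ plus a nonzero form not involving $z$.

Consequently $1/\widehat w_\nu$ equals $z_\nu^2$ times a polynomial in $z$ with nonzero constant term. Distinct monomials in these functions have distinct lowest-degree terms, so they are linearly independent.
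\end{proof}

Consider finite sums $\sum_\nu S^\nu h_\nu(x)$, where $\nu\in\Delta_N$ and $h_\nu$ is a rational function of $x=(x_0,\ldots,x_N)$, with multiplication given by $S^\nu S^{\nu'}=S^{\nu+\nu'}$ and $h(x)S^\nu=S^\nu h(x+\nu)$. They act on the rotor chain by $S^\nu h(x)\,e_\delta=h(a+\delta)\,e_{\delta+\nu}$. Up to the scalar $|a|^2/2$, the matrix of the chain is
\[
 H=H_0+t\sum_{i=1}^N\bigl(S^{\rho_i}+S^{-\rho_i}\bigr),\qquad H_0=\tfrac12|x|^2.
\]
Note that $[H_0,S^\nu h]=S^\nu L_\nu h$, where $L_\nu(x)=\nu\cdot x+|\nu|^2/2$. Call a rational function \emph{admissible} if its denominator is a product of forms $\nu\cdot x+\text{const}$ with $\nu$ nonresonant. Its degree is that of the numerator minus that of the denominator.

\begin{lem}[Resonant normal form]\label{lem:normal}
There is a series $\cU=1+O(t)$ with admissible coefficient functions such that
\[
 \cU H\cU^{-1}=H_0+\sum_{r\ge1}t^r\sum_{\nu\in\cL}S^\nu h_{r,\nu}(x),
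\]
where each inner sum is finite and the following hold.
\begin{enumerate}
\item Each $h_{r,\nu}$ is admissible of degree at most $2-2r$.
\item The function $h_{r,0}$ is a sum over the intervals in $[0,N]$ with at most $r+1$ sites. Each summand involves only the variables of its interval and is determined by the length of the interval and its position modulo $P$.
\item If $r\le k$ and $\nu\ne0$, then $h_{r,\nu}=0$ unless $r=k$ and $\pm\nu$ is a reaction. For a reaction $\nu$, the limit of $\hbar^{2-2k}h_{k,\pm\nu}(\Omega/\hbar)$ as $\hbar\to0$ is $\widehat w_\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Temporarily give each signed root its own variable in place of $t$. A monomial $\mathbf m$ in these variables has a degree $|\mathbf m|$ and a total shift $\nu(\mathbf m)$. A \emph{local term} is an expression $\mathbf m\,S^{\nu(\mathbf m)}h(x)$ in which the indices of the roots in $\mathbf m$ form an interval, and $h$ is admissible and involves only the sites of those roots.

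Local terms on disjoint sets of sites commute. Otherwise their commutator is a local term with coefficient $h(x+\nu')h'(x)-h(x)h'(x+\nu)$, which has degree at most $\deg h+\deg h'-1$.

Initially $H-H_0$ is a sum of local terms with $\deg h\le2-2|\mathbf m|$. For $r=1,2,\ldots$ in turn, let $A$ be the sum of $\mathbf m\,S^\nu h/L_\nu$ over the current terms with $|\mathbf m|=r$ and $\nu\notin\cL$, and conjugate by $e^A$. The commutator $[A,H_0]$ cancels these terms. Every other new term is local and has order greater than $r$. The degree bound persists because
\[
 (1-2r)+(2-2r')-1=2-2(r+r').
\]
The limit is the required normal form, and (1) follows. The coefficient of $\mathbf m$ depends only on the divisors of $\mathbf m$ and on which of their shifts are resonant. This gives (2).

A local term of order at most $k$ has its shift supported on at most $k+1$ consecutive sites. If the shift is nonzero and resonant, Lemma~\ref{lem:short} forces $\mathbf m$ to consist of the $k$ signed roots of a reaction or of its negative. This proves the first part of (3).

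To compute the coefficient, let $\nu=\sigma_1+\cdots+\sigma_k$ be such a shift. For $J\subseteq[k]=\{1,\ldots,k\}$, put $\nu_J=\sum_{j\in J}\sigma_j$ and $u(J)=L_{\nu_J}(x)$. Let $S^{\nu_J}v_J$ be the coefficient in $\cU^{-1}$ of the corresponding squarefree monomial. The normal form has no term with this monomial when $\varnothing\ne J\ne[k]$. Comparing coefficients in $H\cU^{-1}=\cU^{-1}(\cU H\cU^{-1})$ gives $v_\varnothing=1$ and
\[
 u(J)v_J+\sum_{j\in J}v_{J\setminus\{j\}}=
 \begin{cases}h_{k,\nu},&J=[k],\\0,&\text{otherwise.}\end{cases}
\]
On the hyperplane $u([k])=0$, it follows that $(-1)^{k-1}h_{k,\nu}$ is the sum, over all orderings of $[k]$, of the product of $1/u(J)$ over the nonempty proper initial segments $J$.

Nonconsecutive roots are orthogonal, so $u$ is a linear combination of the indicators $[j\in J]$ and $[j,j+1\in J]$. Such combinations that vanish at $[k]$ form a space of dimension $2k-2$. On the hyperplane, therefore,
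\[
 u(J)=\sum_{j=1}^{k-1}\Bigl(u_j^+\,[j\in J,\ j+1\notin J]+u_j^-\,[j\notin J,\ j+1\in J]\Bigr),
\]
with $u_j^+=u(\{1,\ldots,j\})$ and $u_j^-=u(\{j+1,\ldots,k\})$. For any function of this form, the sum over orderings equals $\prod_j(1/u_j^++1/u_j^-)$. To see this when all $u_j^\pm$ are positive, fix $T_1=0$ and integrate
\[
 \exp\Bigl(-\int_{\mathbb R}u(\{j:T_j\le T\})\,dT\Bigr)
\]
over $(T_2,\ldots,T_k)\in\mathbb R^{k-1}$. Splitting according to the order of the $T_j$ gives the sum, and using the variables $T_{j+1}-T_j$ gives the product. The identity is rational, so it holds in general.

Since $u_j^++u_j^-=-\sigma_j\cdot\sigma_{j+1}$, this yields $h_{k,\nu}=\prod_j\sigma_j\cdot\sigma_{j+1}/(u_j^+u_j^-)$ on the hyperplane. The point $x=\Omega/\hbar-\nu/2$ lies on it, and by (1) the constant shift does not affect the limit in (3). Letting $\hbar\to0$ gives \eqref{eq:amplitude}, which is unchanged when all $\sigma_j$ are negated.
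\end{proof}

\begin{thm}[Reactions from nearest-neighbour moves]\label{thm:rotor}
For every reaction system $\cR$ and every $c$, there is $c'$ such that $\React_{\cR,c}\le_T\Rotor_{c'}$.
\end{thm}

\begin{proof}
Let $\varphi$ be the input pattern, and let $\K$ be the field generated by its labels and the entries of $\Omega$. Put
\[
 R=\K[[\xi,\gamma]],\qquad t=\gamma\,\xi^{2-2k},\qquad
 \mathcal X=\xi^{-k}\bigl(\Omega+\xi R^{N+1}\bigr).
\]
If $h$ is admissible of degree at most $e$, then $\xi^{ke}h(\xi^{-k}(\Omega+y))$ is a formal power series in $\xi$ and $y$. By Lemma~\ref{lem:normal}, for $x\in\mathcal X$,
\begin{equation}\label{eq:scaling}
 t^rh_{r,\nu}(x)\in\gamma^r\xi^{2(r-k)}R.
\end{equation}
Each derivative in $x$ gains a further factor $\xi^k$, and Taylor's formula applies on $\mathcal X$. Modulo $\xi$, the terms with $r>k$ vanish and the reaction terms become $\gamma^k\widehat w_\nu$.

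It remains to compensate for the diagonal part $F=\sum_{r\le k}t^rh_{r,0}$. On $\mathcal X$, its gradient has entries in $\gamma\xi^{2-k}R$ and its higher derivatives lie in $\gamma\xi^2R$. The map
\[
 a\longmapsto\xi^{-k}\Omega+\varphi-\nabla F(a)
\]
thus preserves $\mathcal X$ and contracts differences by a factor $\xi^2$. Apply it $k$ times, starting from $\xi^{-k}\Omega+\varphi$. The resulting vector $a$ satisfies
\[
 a+\nabla F(a)\equiv\xi^{-k}\Omega+\varphi\pmod{\xi R}.
\]
For $\delta\in\cL$ one has $\Omega\cdot\delta=0$, so
\[
 (H_0+F)(a+\delta)-(H_0+F)(a)\equiv U_\varphi(\delta)\pmod{\xi R}.
\]

The normal form preserves the span of $\{e_\delta:\delta\in\cL\}$. After subtracting the scalar $(H_0+F)(a)$, its matrix there has entries in $R$. This matrix equals $U_\varphi$ at $\gamma=0$, and modulo $\xi$ it equals
\[
 U_\varphi+\gamma^k\sum_\nu\widehat w_\nu\bigl(S^\nu+S^{-\nu}\bigr),
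\]
summed over the reactions supported in $[0,N]$. Apply Lemma~\ref{lem:series} with $\gamma$ as the series variable. Conjugation by $\cU$ does not change the perturbation series, and the recursion on $\cL$ divides only by nonzero elements of $\K$. Hence
\begin{equation}\label{eq:limit}
 \Ero(a;t)-F(a)\equiv\Ere(\varphi,\widehat w;\gamma^k)\pmod{\xi R}.
\end{equation}

By Lemma~\ref{lem:normal}(2), $a_i$ is a rational function determined by $i$ modulo $P$ and by the part of $\varphi$ within distance $k^2$ of $i$. Thus $a$ arises from a pattern of bounded complexity $c'$ by substituting fixed rational functions for its labels. The forms \eqref{eq:forms} remain nonzero at $\gamma=0$ under this substitution. The coefficient of $\gamma^{kr}$ on the left of \eqref{eq:limit} can therefore be computed in polynomial time from $\Ero_1,\ldots,\Ero_{kr}$. This gives $\Ere_r(\varphi,\widehat w)$.

After its known denominator is cleared, $\Ere_r(\varphi,w)$ has polynomially many unknown rational coefficients. The value just computed gives a linear system for them. The solution is unique because the $\widehat w_\nu$ are algebraically independent.
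\end{proof}

\section{Selecting a Pattern in the Gap Chain}\label{sec:gap}

The gap chain sums over all compositions, whereas a rotor chain has one prescribed pattern. Two selections bridge this difference. Expanding at $\theta=1$ fixes the multiset of parts, and the perturbation coefficients of orders two and four then fix their order. The number of filters stays bounded even though the parts are polynomially large, which is what makes interpolation in the labels possible.

A pattern of bounded complexity can be written as
\begin{equation}\label{eq:template}
 a=X_0Y_1^{q_1}X_1\cdots Y_h^{q_h}X_h,
\end{equation}
with $q_j\ge1$, $|Y_j|\ge5$, and a bounded number of nonempty words of bounded length. One may assume that no label occurs twice in $X_0Y_1X_1\cdots Y_hX_h$, since labels can be identified afterwards. Denote the labels by $b_1,\ldots,b_p$, and assume $N\ge2$.

\begin{lem}[Recognition of the order]\label{lem:order}
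If a rearrangement $g$ of \eqref{eq:template} satisfies $\Ero_2(g)=\Ero_2(a)$ and $\Ero_4(g)=\Ero_4(a)$ as rational functions, then $g$ is $a$ or its reversal.
\end{lem}

\begin{proof}
Join two labels if they occur consecutively in $a$. This graph has no cycle of length less than five, and $a$ traverses each edge in only one direction. By \eqref{eq:excursion},
\[
 \Ero_2(g)=-\sum_{i=1}^N\Bigl(\frac1{g_{i-1}-g_i+1}+\frac1{g_i-g_{i-1}+1}\Bigr).
\]
For distinct labels $x,y$, the residue along $x-y+1=0$ counts their adjacencies in $g$. These counts agree with those of $a$ and add up to $N$. Hence $g$ is a walk in the graph.

Let $x\ne z$ have a common neighbour $y$. They are nonadjacent, and $y$ is unique. Consider the pole of $\Ero_4(g)$ along $x-z+1=0$. Only energies at distances one and two occur in $\Ero_4$, and those at distance one do not vanish on this hyperplane. The points at distance two are
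\[
 \pm(\rho_i+\rho_{i+1}),\qquad \pm\rho_i\pm\rho_j\ \ (|i-j|\ge2),\qquad
 \pm(\rho_i-\rho_{i+1}),\qquad \pm2\rho_i.
\]
Their energies have constant terms $1,2,3,4$, respectively. Each linear part is a sum of two differences of adjacent labels, so it cannot be $j(x-z)$ with $j\ge2$. Only the first type contributes. Each occurrence of $xyz$ or $zyx$ contributes the residue
\[
 -\Bigl(\frac1{x-y+1}+\frac1{y-z+1}\Bigr)^2\Big|_{z=x+1}\ne0.
\]
Thus the triples of $a$ occur equally often in $g$, up to reversal, and they account for all $N-1$ triples of $g$.

Consecutive triples share an edge, so all are oriented alike. After a possible reversal, $g$ follows the directions of $a$. It must begin with the first label of $X_0$, which has no incoming edge. Its only choices then occur at the ends of the words $Y_j$, and the multiplicities of the labels determine them.
\end{proof}

\begin{thm}[Patterns from a uniform chain]\label{thm:gap}
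For every $c$, one has $\Rotor_c\le_T\Gap$.
\end{thm}

\begin{proof}
It suffices to compute $\Ero(a;t)$ modulo $t^{r+1}$, with $r\ge4$. The series is first evaluated on a grid of integer labels.

\emph{The grid.} For any rearrangement $g$, the coefficients $\Ero_2(g)$ and $\Ero_4(g)$ are signed sums of $O(N^2)$ terms from a bounded list. Over a fixed common denominator, their numerators have degree less than a constant $C\ge2$. Take integers
\[
 M^{C^j}\le b_j\le M^{C^j}+M\qquad(1\le j\le p),
\]
with $M>4$. No nonzero integer polynomial of degree less than $C$, whose coefficients have absolute sum at most $M$, vanishes at such a point. Indeed, each monomial takes a value between $M^e$ and $2^CM^e$, and distinct monomials give distinct multiples $e$ of $C$. The largest monomial therefore dominates.

Choose $M\ge r+2$, polynomially bounded in $N$ and $r$, so that this applies to the forms \eqref{eq:forms} and to all differences of the numerators above. Also take $M$ larger than the degree of the explicit denominator of $\Ero_r$. Fix a grid point, regard $a$ as a composition of $G=\sum a_i$, and let $H=\Phi+t(\Adj+B)$. The integer $G$ is polynomially bounded.

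\emph{The multiset of parts.} Substitute $\theta=(1+\eta)^{1/2}$. The identity
\[
 \sum_{\ell=1}^{g-1}(g-\ell)(1+\eta)^{\ell-1}=\frac{(1+\eta)^g-1-g\eta}{\eta^2}
\]
gives
\begin{equation}\label{eq:moments}
 \Phi(g)=\sum_{j\ge2}\eta^{j-2}\sum_i\binom{g_i}{j}.
\end{equation}
The entries of $B$ have poles of bounded order at $\eta=0$. Put $t=\eta^Jt'$, with a constant $J$ so large that $H\equiv\Phi\pmod{\eta^{2p}}$. Apply Lemma~\ref{lem:filter} in the variable $\eta$ once for each $j=2,\ldots,2p$, selecting the compositions with
\[
 \sum_i\binom{g_i}j=\sum_i\binom{a_i}j.
\]
At each stage, the possible values are integers between $0$ and $G^{2p}$.

The selected compositions have the same power sums as $a$ in degrees $0,\ldots,2p$. In particular,
\[
 \sum_i\prod_{j=1}^p(g_i-b_j)^2=0.
\]
Every part is therefore one of the $b_j$, and a Vandermonde system determines the multiplicities. The selected compositions are exactly the rearrangements of $a$.

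Let $\Pi$ be the projection onto the final summand. By Lemma~\ref{lem:filter}(2), applied at each stage, it has entries in $\Q[t'][[\eta]]$, and at $t'=0$ it is the coordinate projection onto the rearrangements. Extend scalars to $\Q((\eta))[[t]]$, and let $A$ be the restriction of $H-\Phi(a)$ to the image of $\Pi$. Its moments can be computed to any given orders in $t$ and $\eta$, in polynomial time.

\emph{Diagonalization to order $r$.} Let $g$ be a rearrangement. All compositions $g+\delta$ within distance $r$ have parts at least $2$, so $B$ vanishes on them. By \eqref{eq:moments}, the constant term of $\Phi(g+\delta)-\Phi(g)$ is $U_g(\delta)$, which is nonzero for $\delta\ne0$ by the choice of grid. The recursion of Lemma~\ref{lem:series} produces $\psi_g=e_g+O(t)$ and $E_g(\eta,t)$ with
\[
 (H-\Phi(a))\psi_g\equiv E_g\psi_g\pmod{t^{r+1}}.
\]
The coefficients of $E_g$ up to order $r$ are regular at $\eta=0$, where they equal those of $\Ero(g;t)$. The odd ones vanish.

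The operator $H-\Phi(a)-E_g$ is invertible on $\ker\Pi$, since modulo $t$ it is diagonal there with nonzero entries. Hence $\Pi\psi_g\equiv\psi_g\pmod{t^{r+1}}$. The vectors $\Pi\psi_g$ form a basis of the image of $\Pi$, in which
\[
 A\equiv\diag(E_g)\pmod{t^{r+1}}.
\]

\emph{The order of parts.} Apply Lemma~\ref{lem:filter} to $A/t^2$, now in the variable $t$ over $\Q((\eta))$, and select the value $[t^2]E_a$. Subtract it, divide by $t^2$, and select $[t^4]E_a$. The candidate values are signed sums of $O(N^2)$ terms from a bounded list of explicit rational functions of $\eta$. There are polynomially many of them.

The composition $a$ and its reversal survive both filters. They are distinct and have the same series. By setting $\eta=0$, the choice of grid and Lemma~\ref{lem:order} exclude all other rearrangements. The trace of $A$ on the surviving summand is therefore $2E_a$ modulo $t^{r+1}$. Setting $\eta=0$ gives $\Ero(a;t)$ modulo $t^{r+1}$ at the grid point.

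Repeat this for all $(M+1)^p$ grid points, clear the known denominators, and interpolate.
\end{proof}

\section{Recovering the Gap Chain from the Ising Model}\label{sec:ising}

The gap chain appears in the transfer matrix on rows that alternate $0101\cdots$ except at a prescribed number of pairs $11$. Runs of two ones act as movable walls, and the distances between them are the gaps. The weights are scaled so that the interaction between walls and their motion appear at the same order. The first lemma is the reason that a wall moves by only one step at that order.

Put $\theta=\eps^2$. On formal linear combinations of binary words of a common length, define a bilinear form by $\langle u,v\rangle=\eps^{\operatorname{dist}(u,v)}$, where $\operatorname{dist}$ is Hamming distance. The form is multiplicative under concatenation. Call $\sA=10$, $\sB=01$, and $\sO=00$ \emph{cells}. Let $\mathcal W_L$ be the set of words of length $2L$ that avoid $11$ and have $L$ or $L-1$ ones. These have the forms $\sA^*\sB^*$ and $\sA^*\sB^*\sO\sA^*\sB^*$. Their Gram matrix $\Gamma_L$ is congruent to the identity modulo $\eps$, so it is invertible over $\Z[[\eps]]$. For $1\le c\le L$, put $x_c=\sA^{c-1}\sO\sB^{L-c}$.

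\begin{lem}[Locality of the inverse Gram matrix]\label{lem:gram}
The entry $\Gamma_L^{-1}(x_c,x_{c'})$ vanishes for $|c-c'|\ge2$. For $|c-c'|=1$ it equals $-\kappa$, where
\[
 \kappa=\frac{\theta^3}{(1-\theta)^2(1+2\theta)}.
\]
For $c=c'$ it is an element $d(c,L+1-c)$ of $\Q(\theta)$ that depends only on which of its two arguments equal $1$.
\end{lem}

\begin{proof}
One has $\langle\sA,\sB\rangle=\theta$ and $\langle\sA,\sO\rangle=\langle\sB,\sO\rangle=\eps$. In a word $\sA^i\sB^p\sO\sA^q\sB^j$, call the interval of cells occupied by $\sB^p\sO\sA^q$ the \emph{window}. Modify the word as follows. If $p>0$, replace the first cell of the window by $\sB-\theta\sA$. If $q>0$, replace its last cell by $\sA-\theta\sB$. If $pq=0$, also replace $\sO$ by
\[
 \sO-\eps\sA\quad(p=0<q),\qquad
 \sO-\eps\sB\quad(q=0<p),\qquad
 \sO-\frac{\eps(\sA+\sB)}{1+\theta}\quad(p=q=0).
\]
The result is the original word plus a combination of words of $\mathcal W_L$ with a shorter window or with no $\sO$. The modified words and the words $\sA^*\sB^*$ therefore form a basis.

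In each modified word, the first factor of the window is orthogonal to $\sA$ and the last is orthogonal to $\sB$. Consequently it is orthogonal to all words $\sA^*\sB^*$ and to all modified words with a different window. The new Gram matrix $\widetilde\Gamma$ is block diagonal, and the block of a window depends only on its length.

If $Y$ is the change-of-basis matrix, then $\Gamma_L^{-1}=Y\widetilde\Gamma^{-1}Y^{\mathsf T}$. The word $x_c$ occurs only in modified words with $\sO$ at cell $c$ and $p,q\le1$, where its coefficient is $(-\theta)^{p+q}$. This proves the vanishing for $|c-c'|\ge2$ and the stated dependence of the diagonal entries. They are even in $\eps$, since changing the sign of $\eps$ conjugates $\Gamma_L$ by the parity of the number of ones.

For $c'=c+1$, only the window $\{c,c+1\}$ contributes. Its two vectors are $(\sO-\eps\sA)(\sA-\theta\sB)$ and $(\sB-\theta\sA)(\sO-\eps\sB)$, with Gram matrix
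\[
 (1-\theta)^2\begin{pmatrix}1+\theta&\theta\\\theta&1+\theta\end{pmatrix}.
\]
Multiplying the off-diagonal entry of its inverse by $\theta^2$ gives $-\kappa$.
\end{proof}

The function in the definition of the gap chain is
\begin{equation}\label{eq:chi}
 \chi(g,g')=\bigl(d(2,2)-d(g,g')\bigr)/\kappa.
\end{equation}

\begin{thm}[The gap chain inside the transfer matrix]\label{thm:ising}
One has $\Gap\le_TI$.
\end{thm}

\begin{proof}
Given $G$ and $N$, put $n=2G+N+2$ and $K=N+2$. Identify a row with its set of ones $S\subseteq\Z_n$, and write $[S]$ for the corresponding basis vector. Let $k_0(S)$ and $k_1(S)$ count its adjacent pairs $00$ and $11$. Then
\begin{equation}\label{eq:balance}
 k_0(S)-k_1(S)=n-2|S|.
\end{equation}
Let $\Gamma$ be the Gram matrix of all rows, and let $D$ be diagonal with entries $D_S=\alpha^{k_0(S)}\beta^{k_1(S)-K}$. For $m\ge1$, the oracle supplies
\[
 \tr(D\Gamma)^m=\beta^{-Km}Z_{m,n}(\alpha,\beta,\eps).
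\]

\emph{The first filter.} Modulo $\eps$, the matrix $D\Gamma$ equals $D$, which has at most $(n+1)^2$ distinct diagonal entries. The entry $1$ belongs to the set
\[
 \cP=\{S:k_0(S)=0,\ k_1(S)=K\}.
\]
Apply Lemma~\ref{lem:filter} in the variable $\eps$ over $\Q(\alpha,\beta)$. The selected summand is spanned by the columns of a unique matrix $C$ whose rows indexed by $\cP$ form the identity. The restriction of $D\Gamma$ has a matrix $\Lambda$, indexed by $\cP$, with
\begin{equation}\label{eq:invariant}
 \Gamma C=D^{-1}C\Lambda.
\end{equation}
The moments of $\Lambda$ can be computed to any given order in $\eps$.

Put $\Gamma'=\Gamma-1$, which is divisible by $\eps$. Row by row, \eqref{eq:invariant} reads
\begin{equation}\label{eq:fixed}
 \Lambda=1+(\Gamma'C)_{\cP},\qquad
 C_R=(\Gamma'C)_R\,D_R(\Lambda-D_R)^{-1}\quad(R\notin\cP).
\end{equation}
These equations determine the coefficients of successive powers of $\eps$ as integer polynomials in the quantities $1/(1-D_R)$. Now change variables:
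\[
 \alpha=s,\qquad\beta=\tau s^4,\qquad
 D_R=\tau^{k_1(R)-K}s^{v(R)},\qquad v(R)=k_0(R)+4(k_1(R)-K).
\]
For $R\notin\cP$, the quantity $1/(1-D_R)$ lies in $\Q(\tau)[[s]]$, whatever the sign of $v(R)$. Hence $C$ and $\Lambda$ have entries in $\Q(\tau)[[s,\eps]]$, and \eqref{eq:fixed} has a unique solution modulo each power of $s$. Over this ring and these quotients, the equation for $R\notin\cP$ is equivalent to
\begin{equation}\label{eq:rows}
 (\Gamma C)_R=D_R^{-1}C_R\Lambda\quad\text{if }v(R)\le0,\qquad
 C_R\Lambda=D_R(\Gamma C)_R\quad\text{if }v(R)>0.
\end{equation}

\emph{Wall vectors.} Let $W(S)$ be the set of ones of $S$ that are adjacent to another one. A \emph{double} is a maximal run of exactly two ones. Define
\[
 \psi_S=\sum_{J\subseteq W(S)}(-\eps)^{|J|}[S\setminus J],\qquad \lambda_S=(1-\theta)^{|W(S)|}.
\]
Thus $\psi_S$ has the factor $[1]-\eps[0]$ at each site of $W(S)$. That factor is orthogonal to $[0]$, so
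\begin{equation}\label{eq:overlap}
 \langle[R],\psi_S\rangle=
 \begin{cases}\lambda_S\,\eps^{\operatorname{dist}(R,S)},&R\supseteq W(S),\\0,&\text{otherwise.}\end{cases}
\end{equation}
Two facts control the powers of $s$.
\begin{enumerate}
\item[(a)] Let $S\in\cP$ and $R\supseteq W(S)$, with $R\ne S$. Then either $v(R)\ge4$, or $R$ has the same pairs $11$ as $S$ and $v(R)=k_0(R)=2$. Indeed, $k_1(R)\ge K$. If equality holds, then $k_0(R)$ is even by \eqref{eq:balance}, and $k_0(R)=0$ would force $R=S$.
\item[(b)] Let $S\ne\Z_n$ and $J\subseteq W(S)$. By \eqref{eq:balance}, $v(S\setminus J)-v(S)=2|J|-5e$, where $e$ counts the pairs $11$ of $S$ that meet $J$. This is additive over the maximal intervals of $J$. An interval contributes $-1$ if it is a double of $S$, and at most $-3$ otherwise. If $S\in\cP$ and $J$ is a union of doubles, then $S\setminus J$ determines $S$: refill each run of $3j+1$ zeros as $0(110)^j$.
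\end{enumerate}

Let $T\in\cP$ and let $J$ be a double of $T$. Between the nearest other sites of $W(T)$, the row reads $0\,\sA^{c-1}\,11\,\sB^{L-c}\,0$ for some $c$ and $L$. For $w\in\mathcal W_L$, let $T[w]$ be the row in which this segment is replaced by $0w0$. Then $T[x_c]=T\setminus J$. Each $T[w]$ has $W(T[w])=W(T)\setminus J$, $k_1=K-1$, and $k_0\in\{1,3\}$. Put
\[
 z_{T,J}=(1-\theta)^2\sum_{w\in\mathcal W_L}\Gamma_L^{-1}(w,x_c)\,\psi_{T[w]}.
\]
By (b), this vector is supported on rows with $v<0$. Moreover,
\begin{equation}\label{eq:dual}
 \langle[R],z_{T,J}\rangle=
 \begin{cases}\lambda_T,&R=T\setminus J,\\0,&\text{for all other }R\notin\cP\text{ with }v(R)\le0.\end{cases}
\end{equation}
To prove this, one may assume $R\supseteq W(T)\setminus J$, by \eqref{eq:overlap}. The conditions on $R$ then force $k_1(R)=K-1$ and $k_0(R)\le3$. On the segment, $R$ reads $0w'0$ with $w'$ avoiding $11$. If $w'$ has $L-j$ ones, the segment contains $2j+1$ pairs $00$, so $w'\in\mathcal W_L$. By \eqref{eq:overlap} and the definition of $\Gamma_L^{-1}$, the inner product vanishes unless $w'=x_c$. In that case $R$ has no pair $00$ outside the segment. Hence $R=T\setminus J$, and the inner product is $\lambda_T$.

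\emph{The summand to first order.} Column $T$ of $C$ satisfies
\begin{equation}\label{eq:first}
 C_{\cdot,T}\equiv\psi_T+s\tau\theta\sum_{J\text{ a double of }T}z_{T,J}\pmod{s^2}.
\end{equation}
By uniqueness, it suffices to check that the right side solves the equations modulo $s^2$. Its $\cP$-rows form the identity. Define $\Lambda$ from it by the first equation of \eqref{eq:fixed}. Then \eqref{eq:overlap} and (a) give $\Lambda\equiv\diag(\lambda_T)\pmod s$.

For $v(R)>0$, both sides of \eqref{eq:rows} vanish modulo $s^2$, by (a) and (b). For $R\notin\cP$ with $v(R)\le0$, equations \eqref{eq:overlap} and \eqref{eq:dual} show that the left side, in column $T$, is $s\tau\theta\lambda_T$ if $R$ is $T$ with one double removed, and zero otherwise. The right side is the same. Indeed, the proposed row $C_R$ vanishes if $v(R)=0$. By (b), the only terms of $\psi_T$ with $v=-1$ are the terms $\theta[T\setminus J]$ for doubles $J$, and for these $D^{-1}=s\tau$. This proves \eqref{eq:first}.

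\emph{The restriction to second order.} For $S\in\cP$, multiply \eqref{eq:invariant} on the left by the coefficient row of $\psi_S$. This gives
\begin{equation}\label{eq:test}
 \langle\psi_S,C_{\cdot,T}\rangle=(M\Lambda)_{S,T},\qquad
 M_{S,T}=\sum_{J\subseteq W(S)}(-\eps)^{|J|}D_{S\setminus J}^{-1}\,C_{S\setminus J,T}.
\end{equation}
Both sides can now be evaluated modulo $s^3$.

By \eqref{eq:rows}, $C_R$ is divisible by $s^{v(R)}$ when $v(R)>0$. On the left of \eqref{eq:test}, only $R=S$ and the rows $R\supseteq W(S)$ with $v(R)=2$ therefore matter. For the latter,
\[
 C_{R,T}\equiv s^2\langle[R],\psi_T\rangle/\lambda_T\pmod{s^3}.
\]
By (a), this vanishes unless $T=S$. Hence the left side of \eqref{eq:test} is congruent to
\[
 \diag\bigl(\lambda_S(1+s^2e_S)\bigr),\qquad e_S=\sum_R\theta^{\operatorname{dist}(R,S)},
\]
summed over these rows $R$. Between consecutive runs of length at least two, $S$ has a \emph{gap} $0(10)^{g-1}$ with $g\ge1$. Each such $R$ is obtained by complementing an interval of one gap that begins and ends with a one. There are $g-\ell$ such intervals of length $2\ell-1$. Thus
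\begin{equation}\label{eq:potential}
 e_S=\sum_{\text{gaps}}\ \sum_{\ell=1}^{g-1}(g-\ell)\,\theta^{2\ell-1}.
\end{equation}

In $M$, fact (b) leaves only the sets $J$ consisting of at most two doubles. Insert \eqref{eq:first}, and let $u_S$ be the number of doubles of $S$. By the last sentence of (b), the vectors $\psi_T$ contribute only to the diagonal, where they give
\[
 1+u_Ss\tau\theta^2+\binom{u_S}2s^2\tau^2\theta^4.
\]
The vectors $z_{T,J'}$ contribute only when $J$ is a single double. The row $S\setminus J$ has $K-1$ pairs $11$, so it occurs in $z_{T,J'}$ only if it equals some $T[w]$. Its three pairs $00$ are consecutive, which forces $w=x_{c'}$ for some $c'$. Then $S$ is obtained from $T$ by moving $J'$ from cell $c$ to cell $c'$ of its segment. Let $Q_{S,T}$ be the sum of $\Gamma_L^{-1}(x_{c'},x_c)$ over all moves taking $T$ to $S$, including those with $c'=c$. Then
\begin{equation}\label{eq:second}
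 \Lambda\equiv\Bigl(\diag\bigl((1+s\tau\theta^2)^{u_S}\bigr)+s^2\tau^2\theta^2(1-\theta)^2Q\Bigr)^{-1}
 \diag\bigl(\lambda_S(1+s^2e_S)\bigr)\pmod{s^3}.
\end{equation}

\emph{The second filter.} By \eqref{eq:second}, $\Lambda$ is diagonal modulo $s^2$, and its diagonal entries modulo $s$ are powers $(1-\theta)^j$ with $j\le n$. Apply Lemma~\ref{lem:filter} in the variable $s$ over $\Q(\tau)((\eps))$, selecting $j=2N+3$. Call the restriction $\Lambda'$.

For $S\in\cP$, the size of $W(S)$ is $K$ plus the number of runs of at least two ones. The selected rows therefore have $N$ doubles and one run of three ones. Such a row is specified by the position of the triple and by its gaps $(g_0,\ldots,g_N)$, which sum to $G$ by the choice of $n$. The matrix $Q$ does not move the triple. Modulo $s^3$, the selected block thus consists of $n$ identical copies of a matrix indexed by compositions.

On each copy, \eqref{eq:potential} gives $e_S=\theta\Phi(g)$. Lemma~\ref{lem:gram} and \eqref{eq:chi} give $Q=Nd(2,2)-\kappa(\Adj+B)$. Put $t=\tau^2\theta(1-\theta)^2\kappa$. By Lemma~\ref{lem:filter}(1) and \eqref{eq:second}, the matrix
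\[
 \frac1{\theta s^2}\left(\frac{(1+s\tau\theta^2)^N}{(1-\theta)^{2N+3}}\,\Lambda'-1\right)+\frac{tNd(2,2)}{\kappa}
\]
is regular at $s=0$, where it equals $n$ copies of $\Phi+t(\Adj+B)$.

The two filters therefore yield the $\eps$-expansion of $\tr(\Phi+t(\Adj+B))^j$ to any given order, in polynomial time. After multiplication by the $j$th power of a fixed polynomial in $\theta$, this moment is a polynomial in $\tau^2$ and $\theta$ of degree $O(jG)$. A polynomial number of terms determines it exactly. Expressing $\tau^2$ in terms of $t$ completes the reduction.
\end{proof}

\section{Completeness of the Ising Count}\label{sec:completion}

The four reductions are now composed. The statement for binary input follows by padding.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Membership is Proposition~\ref{prop:upper}. For $f\in\SPone$, Theorems~\ref{thm:react}, \ref{thm:rotor}, \ref{thm:gap}, and~\ref{thm:ising} give the chain \eqref{eq:chain}. Its constants depend only on $f$, so $f\le_TI$.

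Let $F\in\#\mathrm{EXP}$ count the accepting paths of a machine running in time $2^{p(|x|)}$, for a polynomial $p$. Let $\operatorname{pad}(x)$ be the integer with binary expansion $1x10^{p(|x|)}$. Define $f(1^{\operatorname{pad}(x)})=F(x)$, and let $f$ vanish on all other unary strings. Then $f\in\SPone$. Its reduction to $I$ computes $F(x)$ in time $2^{\operatorname{poly}(|x|)}$, using arguments whose binary length is polynomial in $|x|$.

If $Z_{m,n}$ were computable in time polynomial in $m$ and $n$, all these queries could be answered in time $2^{\operatorname{poly}(|x|)}$. Testing whether $F(x)>0$ would then give $\mathsf{NEXP}=\mathsf{EXP}$.
\end{proof}

\begin{cor}[Hardness on every open set of weights]\label{cor:open}
Fix a nonempty open set $\mathcal O\subseteq\mathbb R_{>0}^3$. Evaluating $Z_{m,n}$ exactly, given unary $m,n$ and a rational point of $\mathcal O$, is $\SPone$-hard.
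\end{cor}

\begin{proof}
The polynomial has degree at most $mn$ in each variable. Interpolate it on a grid inside a fixed rational box contained in $\mathcal O$.
\end{proof}

\section{Conclusion and Discussion}

Exact counting for the uniform square-lattice Ising model takes polynomial time in zero field and becomes $\SPone$-complete when the field is included as a variable. Counting hardness with only size parameters as input therefore needs no specially constructed local rule. The same lower bound holds for any family of models that contains this one as a specialization, such as the anisotropic triangular-lattice Ising model in a field.

The theorem has definite limits. The reduction makes polynomially many queries, whereas that of \cite{CX26} makes one. It varies $m$ independently of $n$ and uses all three weights. It does not settle square tori, equal couplings, or evaluation at a single fixed rational point. It concerns exact values on finite lattices; for ferromagnetic couplings, randomized approximation takes polynomial time \cite{JS93}.

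Only Section~\ref{sec:ising} uses the Ising weights. Any model whose transfer matrix contains the gap chain after a bounded number of spectral filters inherits the rest of the proof. It would be interesting to find such chains in the monomer--dimer model or in self-avoiding walks.

\section*{AI Methodology}
The results and the text were produced by an AI model. The proofs have not been checked by computer or formalized.

\end{document}
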